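# Sharp boundary behaviour in the Hardy spaces of Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Olsen and Saksman showed that, near the line $\operatorname{Re}s=1/2$, the Hardy space $\mathscr H^2$ of Dirichlet series is locally the classical space $H^2$. We determine the sharp local smoothness and growth for $p\ne2$. For $p>2$, functions in $\mathscr H^p$ are fractionally smooth on this line, and we find the exact order. For $p=4$ it is one quarter of the exponent in Erdős's multiplication table problem. We also find the maximal Hausdorff dimension of the divergence set, and give a short proof of a strengthened local embedding theorem. For $0<p<2$, we show that the local embedding constant for polynomials of length $N$ is $\exp(\Theta((\log\log N)^{1/3}))$, and we find the sharp growth of the Blaschke sum over the zeros.

## 1. Introduction

For $0<p<\infty$, the space $\mathscr H^p$ of [HLS, B] is the completion of the Dirichlet polynomials $F(s)=\sum a_kk^{-s}$ under
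$$\|F\|_p^p=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|F(it)|^p\,dt .$$
Its elements are analytic in $\operatorname{Re}s>1/2$. A central problem is to describe their local behaviour at the boundary and compare it with that of classical $H^p$ functions [OS, SS].

### Previous results

**The case $p=2$.** Every $F\in\mathscr H^2$ satisfies $F/s\in H^2(\operatorname{Re}s>1/2)$ [HLS]. Conversely, given a bounded boundary segment, every $H^2$ function is an $\mathscr H^2$ function plus a function analytic across the segment [OS]. The Blaschke condition characterizes the bounded sequences on which a nonzero $F\in\mathscr H^2$ can vanish [S]. The Dirichlet series converges almost everywhere on the boundary [HS], and the exceptional set can have dimension $1$ [BH].

**The case $p>2$.** The local embedding inequality
$$\int_0^1|F(\tfrac12+it)|^p\,dt\le C_p\|F\|_p^p \tag{1.1}$$
was long known only for even $p$. Chen, Fang, Guo, Hou, Shao and Zhou [C] recently proved it for all $p>2$, using duality, Gaussian replacement and branching random walks. Seip [S] obtained partial results on zeros, leaving open whether the Blaschke condition is sufficient.

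**The case $p<2$.** Here (1.1) fails. Let $K_p(N)$ be its best constant for polynomials $\sum_{k\le N}a_kk^{-s}$. Harper's theorem [Ha] gives $K_p(N)\gg(\log\log N)^{p/4}$. The upper bounds known to me are powers of $\log N$. For example, Helson's inequality [He] gives $K_1(N)\ll(\log N)^{1/2}$. Allu and Mondal [AM] deduced from Harper's theorem that $\mathscr H^p$ is not locally contained in the Nevanlinna class.

### New results

For $p>2$ put
$$\kappa=\frac{p/2-1}{\log(p/2)}\in(1,p/2),\qquad \alpha_p=\frac{\kappa\log\kappa-\kappa+1}{p},\qquad \gamma_p=\frac{e^{1-1/\kappa}}{\kappa}<1 .$$
For $2\le q\le p$ put
$$v(q)=\exp\Big(\frac{p/q-1}{\kappa}\Big)\in[1,p/2],\qquad \beta(q)=\frac1q-\frac{v(q)}p .$$
The function $\beta$ is strictly concave in $1/q$ and vanishes at $q=2$ and $q=p$. Its maximum is $\alpha_p$, attained at $q_*=p/(1+\kappa\log\kappa)$, where $v(q_*)=\kappa$.

**Theorem A.** *Let $2<p<\infty$, $1\le q<p$ and $\alpha>0$. There is a constant $C$ such that*
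$$\Big(\int_0^1|F(\tfrac12+it+ih)-F(\tfrac12+it)|^q\,dt\Big)^{1/q}\le Ch^\alpha\|F\|_p \tag{1.2}$$
*for all $F\in\mathscr H^p$ and $0<h<1$ if and only if $\alpha\le\beta(\max(q,q_*))$.*

In particular, the boundary functions lie in the Sobolev space $W^{\alpha,2}_{\rm loc}$ for $\alpha<\alpha_p$, and in general not for $\alpha>\alpha_p$. The number
$$4\alpha_4=1-\frac{1+\log\log2}{\log2}=0.08607\ldots$$
is the exponent of the multiplication table problem [F]. For every even $p$, the number $p\alpha_p$ is the exponent of the $(p/2)$-dimensional table [K].

**Theorem B.** *For $2<p<\infty$ and $F\in\mathscr H^p$,*
$$\int_0^1\Big(\int_{1/2}^\infty|F'(\sigma+it)|\,d\sigma\Big)^p dt\le C_p\|F\|_p^p .$$

Since $|F(+\infty)|\le\|F\|_p$, this contains (1.1). The proof does not use [C].

**Theorem C.** *Let $2<p<\infty$. For $F=\sum a_kk^{-s}\in\mathscr H^p$, the set of $t$ for which $\sum a_kk^{-1/2-it}$ diverges has Hausdorff dimension at most $\gamma_p$. Equality holds for some $F\in\mathscr H^p$.*

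For example, $\gamma_4=\frac e2\log2=0.942\ldots$.

For $\delta>0$, let $K_p^*(\delta)$ be the supremum of $\int_0^1|F(\frac12+\delta+it)|^pdt$ over $\|F\|_p\le1$.

**Theorem D.** *For $0<p<2$, as $N\to\infty$ and $\delta\to0$,*
$$\log K_p(N)\asymp_p(\log\log N)^{1/3},\qquad \log K_p^*(\delta)\asymp_p(\log(1/\delta))^{1/3}.$$

We do not determine the optimal implied constants.

For $F\not\equiv0$, let $\mathcal Z_F(\delta)=\sum(\operatorname{Re}\rho-\frac12)$. The sum is over the zeros with $\operatorname{Re}\rho>\frac12+\delta$ and $0\le\operatorname{Im}\rho\le1$, counted with multiplicity.

**Theorem E.**

(i) *Let $p>2$. There is a bounded Blaschke sequence on which no nonzero $F\in\mathscr H^p$ vanishes. There is also an $f\in H^p(\operatorname{Re}s>1/2)$ such that $f-F$ is analytic across $\frac12+i[0,1]$ for no $F\in\mathscr H^p$.*

(ii) *Let $0<p<2$. Every nonzero $F\in\mathscr H^p$ satisfies $\mathcal Z_F(\delta)\ll_F(\log(1/\delta))^{1/3}$ as $\delta\to0$. Some $F\in\mathscr H^p$ satisfies $\mathcal Z_F(\delta)\asymp(\log(1/\delta))^{1/3}$.*

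Thus the Blaschke condition characterizes bounded zero sequences only for $p=2$, and the Olsen–Saksman theorem fails for every $p>2$.

## 2. Preliminaries

The letter $\ell$ denotes a prime, and $I=[0,1]$. Constants may depend on $p$ and $q$.

We write $F[z]$ for the Bohr lift, obtained by replacing $\ell^{-s}$ with $z_\ell$. Then $\|F\|_p^p=\mathbb E|F[\chi]|^p$, where the $\chi_\ell$ are independent and uniform on the unit circle. The norm is invariant under vertical translation. By density and Fatou's lemma, it suffices to prove our norm inequalities for polynomials.

For a polynomial $G$ and $z$ in the polydisc, we have [CG]
$$|G[z]|^p\le\prod_\ell(1-|z_\ell|^2)^{-1}\,\mathbb E|G[\chi]|^p. \tag{2.1}$$
Applying a norming functional shows that this also holds for polynomials with values in a normed space.

Put $y_0=1$ and $y_n=\exp(e^n)$ for $n\ge1$. Let $B_n$ be the set of primes in $(y_{n-1},y_n]$, so that $e^n/4\le\log\ell\le e^n$ on $B_n$. We use Mertens' estimates $\sum_{\ell\le x}1/\ell=\log\log x+O(1)$ and $\sum_{\ell\le x}(\log\ell)/\ell=\log x+O(1)$. They give
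$$\sum_{y_m<\ell\le y_n}\ell^{-1-2\sigma}\le n-m+O(1)\qquad(0\le m\le n,\ \sigma\ge-e^{-n}), \tag{2.2}$$
with equality for $\sigma=0$. The prime number theorem and partial summation give
$$\sum_{x<\ell\le x'}\ell^{-1-\sigma-i\tau}=O(1)\qquad(\sigma\ge0,\ 1/\log x\le|\tau|\le1). \tag{2.3}$$

The symbols $g_\ell,g_\omega,g_\tau$ denote independent standard complex Gaussians, so that $\mathbb E|\sum g_\omega x_\omega|^p=c_p(\sum|x_\omega|^2)^{p/2}$. Monomials in these variables are orthogonal and have $L^2$ norm at least $1$. Hence
$$\mathbb E|G[\chi]|^2\le\mathbb E|G[g]|^2,\qquad\text{and in particular}\qquad \mathbb E\Big|\sum c_\ell\chi_\ell\Big|^{2j}\le j!\Big(\sum|c_\ell|^2\Big)^j. \tag{2.4}$$

## 3. Smoothness for $p>2$

The following lemma is the key estimate. We weight each integer by a complex parameter raised to its number of prime factors, and interpolate in that parameter.

**Lemma 1.** *Let $p>2$, $2\le q\le p$, $0\le m<n$ and $\sigma=\operatorname{Re}\zeta\ge-e^{-n}/8$. Let $H=\sum b_kk^{-s}$ be a Dirichlet polynomial in which each $k$ has all its prime factors in $(y_m,y_n]$, and at least one in $B_n$. Then*
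$$\Big(e^m\int_I|H(\tfrac12+\zeta+it)|^qdt\Big)^{1/q}\ll e^{-\sigma e^n/4}\,e^{-\beta(q)(n-m)}\|H\|_p .$$

*Proof.* By translation we may take $\zeta=\sigma$. Put $\varrho=e^{-\sigma e^n/4}$, so that $\ell^{-\sigma}\ll\varrho$ on $B_n$.

*Step 1: the last block.* Let $\mathcal N$ be the set of integers $k>1$ with all prime factors in $B_n$. Chebyshev's bound gives $\sum_{\ell\in B_n\cap[x,ex)}1/\ell\ll e^{-n}$ for every $x>0$. Writing $k=\ell k'$ and using $\prod_{\ell\in B_n}(1-\ell^{-1-2\sigma})^{-1}\ll1$, we obtain
$$\sum_{k\in\mathcal N}k^{-1-2\sigma}\ll\varrho^2,\qquad \sum_{k\in\mathcal N\cap[x,ex)}k^{-1-2\sigma}\ll\varrho^2e^{-n}.$$
Majorizing $1_I$ by a multiple of the Fejér kernel gives
$$\int_I\Big|\sum c_kk^{-it}\Big|^2dt\ll\sum_j\Big(\sum_{e^j\le k<e^{j+1}}|c_k|\Big)^2 .$$
Let $P$ be a polynomial supported on $\mathcal N$. By Cauchy–Schwarz, on the line $\operatorname{Re}s=\frac12+\sigma$ we have $|P|\ll\varrho\|P\|_2$ and $\int_I|P|^2dt\ll\varrho^2e^{-n}\|P\|_2^2$. Hence
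$$\int_I|P(\tfrac12+\sigma+it)|^rdt\ll\varrho^re^{-n}\|P\|_r^r\qquad(r=2,p). \tag{3.1}$$

*Step 2: the other primes.* Let $\Omega(k)$ count, with multiplicity, the prime factors of $k$ in $(p,y_{n-1}]$. Put
$$H_w(t)=\sum b_kw^{\Omega(k)}k^{-1/2-\sigma-it},\qquad|w|^2\le p/2 .$$
This is a value of the Bohr lift at a point with $|z_\ell|^2\le3/4$ for all $\ell$. Apply (2.1) in the variables indexed by $y_m<\ell\le y_{n-1}$, and denote the corresponding torus variables by $\chi'$. By (2.2),
$$|H_w(t)|^r\ll e^{|w|^2(n-m)}\,\mathbb E\big|H[\chi',(\ell^{-1/2-\sigma-it})_{\ell\in B_n}]\big|^r .$$
Integrating, and using (3.1) for each fixed $\chi'$, gives
$$e^m\int_I|H_w|^rdt\ll\varrho^re^{(|w|^2-1)(n-m)}\|H\|_p^r\qquad(r=2,p). \tag{3.2}$$

*Step 3: interpolation.* Write $1/q=(1-\vartheta)/2+\vartheta/p$, $v=v(q)$ and $u=2v/p$. Then $v=(p/2)^{1-\vartheta}$, so $u^{1-\vartheta}v^\vartheta=1$. Apply the three lines theorem, as in the proof of the Riesz–Thorin theorem, to $H_{w(z)}$ with $w(z)=u^{(1-z)/2}v^{z/2}$. With respect to the measure $e^mdt$ on $I$, it gives
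$$\|H_1\|_{L^q}\le\sup_{|w|^2=u}\|H_w\|_{L^2}^{1-\vartheta}\ \sup_{|w|^2=v}\|H_w\|_{L^p}^{\vartheta}.$$
The lemma follows from (3.2), because
$$(1-\vartheta)\frac{u-1}2+\vartheta\frac{v-1}p=\frac vp-\frac1q=-\beta(q).\qquad\square$$

Write $F=a_1+\sum_{n\ge1}G_n$, where $G_n$ collects the terms whose largest prime factor lies in $B_n$. The $G_n[\chi]$ are martingale differences. Interpolating the martingale difference map between $L^2$ and $L^\infty$ of the torus gives
$$\sum_nA_n^p\le2^p\|F\|_p^p,\qquad A_n:=\|G_n\|_p. \tag{3.3}$$

### Sufficiency in Theorem A

Let $2<q<p$ and $\beta=\beta(q)\in(0,1)$. Lemma 1 with $m=0$, and Cauchy's formula on circles of radius $e^{-n}/8$, give
$$\|G_n^{(j)}(\tfrac12+\sigma+i\,\cdot)\|_{L^q(J)}\ll e^{(j-\beta)n}e^{-\sigma e^n/4}\|F\|_p$$
for $j=0,1$, $\sigma\ge0$ and every unit interval $J$. The left side of (1.2) is therefore
$$\ll\|F\|_p\sum_n\min(1,he^n)e^{-\beta n}\ll h^\beta\|F\|_p .$$
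For $q<q_*$, use the case $q=q_*$ and Hölder's inequality. $\square$

Summing the estimate for $j=1$ also gives
$$\int_I|F'(\tfrac12+\delta+it)|\,dt\ll\delta^{\alpha_p-1}\|F\|_p\qquad(0<\delta<1). \tag{3.4}$$

### Proof of Theorem B

Fix $q$ with $\max(2,p/2)<q<p$, and put $\beta=\beta(q)>0$. Let $\mathcal J_m$ be the partition of $I$ into $\lceil e^{m+3}\rceil$ equal intervals. Define the norm
$$\|f\|_{m,q}=\Big(\sum_{J\in\mathcal J_m}|J|\Big(\frac1{|J|}\int_J|f|^q\Big)^{p/q}\Big)^{1/p}.$$
We claim that, for $1\le m<n$ and $\sigma=\operatorname{Re}\zeta\ge-e^{-n}/8$,
$$\|G_n(\tfrac12+\zeta+i\,\cdot)\|_{m,q}\ll e^{-\sigma e^n/4}e^{-\beta(n-m)}A_n. \tag{3.5}$$

Let $J\in\mathcal J_m$ have centre $t_J$. For $z'=(z_\ell)_{\ell\le y_m}$, let $\Phi_J[z']\in L^q(J,dt/|J|)$ be the function
$$t\mapsto G_n[z',(\ell^{-1/2-\zeta-it})_{\ell>y_m}].$$
By Cauchy's formula, for $t\in J$ the number $|G_n(\frac12+\zeta+it)|$ is at most twice the mean of $|\Phi_J[(\ell^{-1/2-\zeta-\xi})_{\ell\le y_m}](t)|$ over the circle $|\xi-it_J|=|J|$. On that circle $\operatorname{Re}(\zeta+\xi)\ge-e^{-m}/8$. Minkowski's inequality, the vector-valued form of (2.1), and (2.2) give
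$$\Big(\frac1{|J|}\int_J|G_n(\tfrac12+\zeta+it)|^qdt\Big)^{p/q}\ll e^m\,\mathbb E\|\Phi_J[\chi']\|^p .$$
Multiply by $|J|\asymp e^{-m}$, sum over $J$, and use $\sum_J\|\Phi_J\|^p\le(\sum_J\|\Phi_J\|^q)^{p/q}$. Lemma 1, applied to $H=G_n[\chi',\cdot\,]$ for each $\chi'$, now proves (3.5).

Let $f_n$ be the step function that equals $\sup_{t\in J}\int_{1/2}^\infty|G_n'(\sigma+it)|\,d\sigma$ on each $J\in\mathcal J_n$. Since $|J|<e^{-n}/16$, Cauchy's formula gives
$$f_n(t)\ll e^n\int_0^\infty\!\!\int_0^{2\pi}\big|G_n(\tfrac12+\sigma+\tfrac18e^{-n+i\varphi}+it)\big|\,d\varphi\,d\sigma .$$
By Minkowski's inequality, Lemma 1 with $q=p$, and (3.5),
$$\|f_n\|_{L^p(I)}\ll A_n,\qquad\|f_n\|_{m,q}\ll e^{-\beta(n-m)}A_n\quad(m<n).$$
Since $f_m$ is constant on the intervals of $\mathcal J_m$ and $q>p/2$, it follows that
$$\int_I(f_mf_n)^{p/2}\le\big(\|f_m\|_{L^p}\|f_n\|_{m,q}\big)^{p/2}\ll\big(e^{-\beta(n-m)}A_mA_n\big)^{p/2}.$$
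The final bound also holds for $m=n$.

Put $r=\lceil p\rceil$. We expand $(\sum f_n)^p\le(\sum f_n^{p/r})^r$ and apply Hölder's inequality, keeping the two extreme indices together:
$$\int_I\Big(\sum_nf_n\Big)^p\ll\sum_{n_1\le\dots\le n_r}e^{-\beta p(n_r-n_1)/r}(A_{n_1}\cdots A_{n_r})^{p/r}\ll\sum_nA_n^p .$$
The last step uses $(A_{n_1}\cdots A_{n_r})^{p/r}\le\sum_jA_{n_j}^p$. Now apply (3.3). $\square$

### The upper bound in Theorem C

As in [KQ], we reduce to Fourier integrals. Take $q=p/\kappa\in(2,p)$, for which $1-q\beta(q)=\gamma_p$. Let $\psi\not\equiv0$ satisfy $\hat\psi\in C_c^\infty(-1,1)$, and put $f(t)=\psi(t)F(\frac12+it)$.

By Theorems A and B, $f$ lies in the Besov space $B^{\beta(q)}_{q,\infty}(\mathbb R)$. Hence, for $0<a<\beta(q)$, we have $f=\mathcal G_a*f_0$ with $f_0\in L^q$, where $\mathcal G_a\ge0$ is the Bessel kernel [St, Ch. V].

Let $S_R$ denote the partial Fourier integral over $[-R,R]$. By the Carleson–Hunt theorem, $S_Rf_0$ converges almost everywhere and $f_0^*=\sup_R|S_Rf_0|\in L^q$. By dominated convergence, $S_Rf=\mathcal G_a*S_Rf_0$ converges wherever $\mathcal G_a*f_0^*<\infty$. The remaining set has Bessel $(a,q)$-capacity zero, and hence dimension at most $1-aq$ [AH, §5.1].

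Finally, $\hat f(\xi)=\sum a_kk^{-1/2}\hat\psi(\xi+\log k)$ and $\sum|a_k|^2<\infty$. Therefore
$$\Big|S_{\log N}f(t)-\psi(t)\sum_{k\le N}a_kk^{-1/2-it}\Big|\ll\sum_{N/e<k<eN}\frac{|a_k|}{\sqrt k}\longrightarrow0 .$$
The entire function $\psi$ has at most countably many zeros. Let $a\uparrow\beta(q)$. $\square$

## 4. Extremal examples for $p>2$

Fix $\theta\in[1/\kappa,1]$, and put
$$b=p/2,\qquad v=\kappa\theta,\qquad u=v/b<1,\qquad\phi(x)=x\log x-x .$$
Since $v\log b=\theta(b-1)$, we have
$$\lambda:=\theta+\phi(v)=b\,(\theta+\phi(u))=v\log(\theta/\gamma_p). \tag{4.1}$$

Let $V$ be large, $M=\lfloor e^{\theta V}/2\rfloor$ and $d=\lceil uV\rceil$. Constants in this section are independent of $V$ unless marked otherwise. For a word $\omega\in\{0,\dots,M-1\}^n$ put
$$\tau_\omega=\sum_{j\le n}2\omega_je^{-jV},\qquad I_\omega=[\tau_\omega,\tau_\omega+e^{-nV}]\subset I.$$
For each $n$ these intervals are disjoint. They define a self-similar Cantor set $\mathcal C$ with natural probability measure $\nu$. By the mass distribution principle, a set of positive $\nu$-measure has dimension at least $(\log M)/V=\theta-O(1/V)$.

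Let $D_j=\{\ell:e^{(j-1)V}<\log\ell\le e^{jV}\}$, and let $\omega|j$ be the prefix of $\omega$ of length $j$. Define
$$Z_{j,\tau}(s)=\frac1V\sum_{\ell\in D_j}\ell^{-1/2+i\tau-s},\qquad F_\omega=\prod_{j=1}^nZ_{j,\tau_{\omega|j}}^{\,d},\qquad P_n=\sum_{|\omega|=n}g_\omega F_\omega .$$

**Lemma 2.** $\mathbb E\|P_n\|_p^p\le C_V\exp\big(n(\lambda V+C\log V)\big)$.

*Proof.* Put $r=\lceil b\rceil$ and $X_{j,\tau}=|Z_{j,\tau}[\chi]|^{2d}$. We have $\sum_{D_j}1/\ell=V+O(1)$. The moment bound (2.4) of order $2\lceil bd\rceil$, Hölder's inequality and Stirling's formula give
$$\mathbb EX_{j,\tau}^b\le e^{V\phi(v)+C\log V}. \tag{4.2}$$
If $\tau_1,\dots,\tau_r\in I$ have mutual distances at least $e^{-(j-1)V}$, we also have
$$\mathbb E\,X_{j,\tau_1}\cdots X_{j,\tau_r}\le e^{r(V\phi(u)+C\log V)}. \tag{4.3}$$
To see this, use (2.4) to replace $\chi$ with Gaussians. By (2.3), the vector $(Z_{j,\tau_k}[g])_{k\le r}$ has covariance at most $\eta\,\mathrm{Id}$, where $\eta=V^{-1}(1+C/V)$. Add an independent complex Gaussian vector to make the covariance exactly $\eta\,\mathrm{Id}$. By the mean value property and Jensen's inequality, this does not decrease the second moment of an analytic polynomial. So the left side of (4.3) is at most $(d!\,\eta^d)^r$, and Stirling's formula applies.

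We now prove a Rosenthal-type recursion for $\Sigma_n=\sum_{|\omega|=n}x_\omega$, where $x_\omega=|F_\omega[\chi]|^2$ and $\Sigma_0=1$. Split the words of length $n$ into $L=\lceil e^V\rceil$ classes, in each of which the points $\tau_\omega$ are $e^{-(n-1)V}$-separated. Within a class,
$$\sum x_\omega\le r\max x_\omega+\Big(\sum_{\omega^1,\dots,\omega^r\text{ distinct}}x_{\omega^1}\cdots x_{\omega^r}\Big)^{1/r}, \tag{4.4}$$
because the sum over distinct tuples is at least $(\sum x_\omega-r\max x_\omega)_+^r$.

Sum (4.4) over the classes. By (4.2) and the independence of the blocks $D_j$, the sum of the first terms has $L^b$ norm at most
$$rL\Big(\sum_{|\omega|=n}\mathbb Ex_\omega^b\Big)^{1/b}\le rL\big(Me^{V\phi(v)+C\log V}\big)^{n/b}.$$
For the second terms, condition on the primes outside $D_n$, and note that $x_\omega=x_{\omega|n-1}X_{n,\tau_\omega}$. By (4.3) and Minkowski's inequality, their sum has conditional $L^r$ norm at most $e^{V\phi(u)+C\log V}M\,\Sigma_{n-1}$. The same bound holds for the conditional $L^b$ norm.

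By (4.1), with $\Lambda=\exp(\lambda V/b+C\log V)$,
$$\|\Sigma_n\|_{L^b}\le\Lambda\|\Sigma_{n-1}\|_{L^b}+rL\Lambda^n .$$
Thus $\|\Sigma_n\|_{L^b}\le(1+nrL)\Lambda^n$. Since $\mathbb E\|P_n\|_p^p=c_p\mathbb E\Sigma_n^b$, the lemma follows. $\square$

**Lemma 3.** *There are constants $C_1,c_0>0$ such that the following hold for large $V$ and $|\omega|=n$.*

(a) *$|F_\omega(\frac12+\sigma+it)|\ge e^{-C_1n}$ for $t\in I_\omega$ and $0\le\sigma\le e^{-nV}$.*

(b) *$|F_\omega(\frac12+it+ih)-F_\omega(\frac12+it)|\gg e^{-C_1n}$ for $h=c_0e^{-nV}$ and $t$ in the left half of $I_\omega$.*

*Proof.* For $\ell\in D_j$ we have $|\ell^{-\sigma-i(t-\tau_{\omega|j})}-1|\le2e^{-jV}\log\ell$. Hence $Z_j:=Z_{j,\tau_{\omega|j}}(\frac12+\sigma+it)=1+O(1/V)$. Since $d\le V$, this gives (a).

For $\sigma=0$ and $t\in I_\omega$,
$$-\frac{\partial}{\partial t}\arg F_\omega(\tfrac12+it)=\frac dV\operatorname{Re}\sum_{j\le n}\frac{T_j}{Z_j},\qquad T_j=\sum_{\ell\in D_j}\ell^{-1-i(t-\tau_{\omega|j})}\log\ell .$$
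Here $|T_j|\le2e^{jV}$. Also $\operatorname{Re}T_n\ge e^{nV}/2$ for large $V$, because $\cos1>1/2$. So the displayed quantity is $\asymp e^{nV}$. For small $c_0$, the argument therefore changes between $t$ and $t+h$ by an amount between a positive constant and $1$. Now (b) follows from (a). $\square$

### Necessity in Theorem A

Apply (1.2) to $P_n$ with $h=c_0e^{-nV}$, and take $L^q$ norms in the Gaussian variables. Lemmas 2 and 3 give
$$(Me^{-V})^{n/q}e^{-C_1n}\ll_Ve^{-\alpha nV}e^{n(\lambda V+C\log V)/p}.$$
Letting $n\to\infty$ and then $V\to\infty$, we get
$$\alpha\le\frac{1-\theta}q+\frac\lambda p .$$
If $q\le q_*$, take $\theta=1$, which gives $\alpha\le\alpha_p$. If $q>q_*$, take $\theta=v(q)/\kappa$. Then $\lambda=\theta p/q-v(q)$, which gives $\alpha\le\beta(q)$. $\square$

### Equality in Theorem C

Choose $\theta_j\in(1/\kappa,\gamma_p)$ tending to $\gamma_p$. By (4.1), the corresponding values of $\lambda$ are negative. By Lemma 2, we may choose $V_j\to\infty$ so that the associated polynomials satisfy $\sum_ne^{(C_1+1)n}\mathbb E\|P_n^{(j)}\|_p<\infty$ for each $j$. Take all the Gaussians independent. For sufficiently small $\varepsilon_j>0$, the series
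$$F=\sum_j\varepsilon_j\sum_ne^{(C_1+1)n}P_n^{(j)}$$
converges in $\mathscr H^p$ almost surely.

Fix $t\in\mathcal C_j$. By Lemma 3(a), $F(\frac12+e^{-nV_j}+it)$ is a centred complex Gaussian with standard deviation at least $\varepsilon_je^n$. By Borel–Cantelli, its modulus tends to infinity almost surely.

By Fubini's theorem, there is a realization of $F$ for which this holds at $\nu_j$-almost every $t$, for every $j$. By Abel's theorem, its Dirichlet series diverges at these points. The divergence set therefore has dimension at least $\sup_j(\theta_j-O(1/V_j))=\gamma_p$. $\square$

## 5. The upper bound in Theorem D

Let $F$ be a Dirichlet polynomial of length $N$, let $\delta\ge0$, and let $n$ be a large integer with $\min(\log N,1/\delta)\le e^n$. Both upper bounds follow from
$$\int_I|F(\tfrac12+\delta+it)|^pdt\le e^{Cn^{1/3}}\|F\|_p^p. \tag{5.1}$$
To prove this, we restrict the Poisson measure to the Möbius image of a rotation-invariant set. Perfekt [P] used this device to prove a Fejér–Riesz inequality for $\mathscr H^1$. Our set confines a random walk to a disc of radius $R=n^{1/3}$.

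In this section all primes are at most $N$. Put $z_\ell=z_\ell(t)=\ell^{-1/2-\delta-it}$. The choice of $n$ gives
$$\sum_{\ell>y_n}|z_\ell|^2=O(1),\qquad\sum_\ell|z_\ell|^2\le n+O(1). \tag{5.2}$$
Let $m$ be Haar measure on the torus, and put
$$\Pi_t(\chi)=\prod_\ell\frac{1-|z_\ell|^2}{|1-\bar z_\ell\chi_\ell|^2},\qquad\varphi_t(w)=\Big(\frac{w_\ell+z_\ell}{1+\bar z_\ell w_\ell}\Big)_\ell .$$
The map $\varphi_t$ sends $m$ to $\Pi_t\,dm$. Let $A_t$ be the set of $w$ in the torus for which
$$\max_x\Big|\sum_{\ell\le x}\bar z_\ell w_\ell\Big|\le R,\qquad\max_x\Big|\sum_{\ell\le x}(\bar z_\ell w_\ell)^2\Big|\le R .$$
This set is invariant under $w\mapsto e^{i\vartheta}w$, and $a=m(A_t)$ does not depend on $t$.

*Step 1: $a\ge e^{-CR}$.* By (5.2), we can cut the primes into $O(n/R^2)=O(R)$ consecutive groups, each with $\sum|z_\ell|^2\le R^2/8$. By Kolmogorov's inequality, with probability at least $1/2$ all partial sums of $\bar z_\ell w_\ell$ within a given group have modulus at most $R/2$.

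Suppose the walk enters the group at a point $Y$ with $|Y|\le R/2$. By rotation invariance, with probability at least $1/6$ the above event occurs and the total increment $\Delta$ makes an angle at most $\pi/3$ with $-Y$. (The angle condition is void if $Y\Delta=0$.) Then the walk stays in the disc of radius $R$, and $|Y+\Delta|\le\max(|Y|,|\Delta|)\le R/2$.

Thus the first condition defining $A_t$ has probability at least $6^{-O(R)}$. The second fails with probability $O(e^{-cR^2})$ by the maximal Hoeffding inequality, since $\sum|z_\ell|^4\le1$. This proves Step 1.

*Step 2: overlap.* Define
$$d\mu_t=a^{-1}1_{\varphi_t(A_t)}\Pi_t\,dm,\qquad W=\int_I\Pi_{t'}\,dt'>0.$$
Then $\mu_t$ is a probability measure. We show that
$$\int W\,d\mu_t\ll a^{-1}ne^{3R}\qquad(t\in I). \tag{5.3}$$
Let $\Pi_{t,j}$ be the part of the product $\Pi_t$ with $\ell\le y_j$. For $w\in A_t$, expanding the logarithm to second order gives
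$$\Pi_{t,j}(\varphi_t(w))=\prod_{\ell\le y_j}\frac{|1+\bar z_\ell w_\ell|^2}{1-|z_\ell|^2}\ll e^{j+3R}.$$
For $0<|t-t'|<1$, take $j=\min(n,\lceil\log(1/|t-t'|)\rceil)$. Then
$$\int\Pi_{t'}\,d\mu_t\ll\frac{e^{j+3R}}a\int\frac{\Pi_{t'}\Pi_t}{\Pi_{t,j}}\,dm=\frac{e^{j+3R}}a\prod_{\ell>y_j}\frac{1-|z_\ell|^4}{|1-z_\ell(t)\overline{z_\ell(t')}|^2}.$$
The product is $O(1)$, by (2.3) if $j<n$ and by (5.2) if $j=n$. Since $\int_Ie^j\,dt'\ll n$, we obtain (5.3).

*Step 3: Jensen's inequality.* For each $w$, the function $\xi\mapsto\log|F[\varphi_t(\xi w)]|$ is subharmonic on the closed unit disc. Averaging over the rotation-invariant set $A_t$ gives
$$\log|F(\tfrac12+\delta+it)|\le\int\log|F[\chi]|\,d\mu_t .$$
Write $|F|^p=(|F|^p/W)\cdot W$ and apply Jensen's inequality to each factor:
$$|F(\tfrac12+\delta+it)|^p\le\int\frac{|F[\chi]|^p}W\,d\mu_t\int W\,d\mu_t\ll\frac{ne^{3R}}{a^2}\int|F[\chi]|^p\,\frac{\Pi_t}W\,dm .$$
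Integrating over $t\in I$ and using Step 1 proves (5.1). $\square$

## 6. The lower bound in Theorem D

The construction uses approximate Euler products whose exponent decreases slowly with the size of the prime. It is suggested by the cube-root slowdown of branching Brownian motion with decreasing variance [FZ]. The change of measure is of the kind used in [Ha].

Let $\epsilon=(2-p)/4$, let $n$ be large, and put $T=I\cap e^{-n}\mathbb Z$. For $\tau\in T$ define
$$U_\tau(s)=\sum_{j=1}^n\Big(1+\epsilon\,\frac{n+1-j}n\Big)\sum_{\ell\in B_j}\big(\ell^{-1/2+i\tau-s}-\ell^{-1}\big),\qquad Q_n=\sum_{\tau\in T}g_\tau e^{U_\tau}.$$

**Lemma 4.** *For $t\in I$ and $0\le\sigma\le e^{-n}$, the Gaussian variable $Q_n(\frac12+\sigma+it)$ has variance $\gg1$. Moreover, $\mathbb E\|Q_n\|_p^p\ll e^{-cn^{1/3}}$ for some $c=c(p)>0$.*

*Proof.* If $|t-\tau|\le e^{-n}$, then $U_\tau(\frac12+\sigma+it)\ll e^{-n}\sum_{\ell\le y_n}(\log\ell)/\ell\ll1$. This proves the first assertion.

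For the second, we must bound $\mathbb E\Sigma^{p/2}$, where $\Sigma=\sum_{\tau\in T}|e^{U_\tau[\chi]}|^2$. Put
$$S_j(\tau)=2\operatorname{Re}\sum_{\ell\le y_j}\big(\chi_\ell\ell^{-1/2+i\tau}-\ell^{-1}\big),\qquad S^*=\max_{1\le j\le n,\ \tau\in T}S_j(\tau).$$
Then
$$|e^{U_\tau[\chi]}|^2=\exp\Big(S_n(\tau)+\frac\epsilon n\sum_{j=1}^nS_j(\tau)\Big). \tag{6.1}$$

*The maximum.* The inequality $\mathbb Ee^{2\operatorname{Re}(x\chi_\ell)}\le e^{|x|^2}$ and (2.2) give $\mathbb Ee^{S_j(\tau)}\ll e^{-j}$ for complex $\tau$ with $|\operatorname{Im}\tau|\le e^{-j}$. The function $e^{S_j}$ is subharmonic in $\tau$. Its maximum on $I$ is therefore at most $e^{2j}$ times its area integral over $[-1,2]\times[-e^{-j},e^{-j}]$. So $\mathbb E\max_Ie^{S_j}\ll1$, and
$$\mathbb P(S^*>x)\ll ne^{-x}. \tag{6.2}$$

*The cost of staying near one level.* Fix $\tau\in T$, and let $\widetilde{\mathbb E}$ be expectation under the probability measure proportional to $e^{S_n(\tau)}d\mathbb P$. We claim that, uniformly in $x\in\mathbb R$,
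$$\widetilde{\mathbb E}\exp\Big(-\frac\epsilon n\sum_{j=1}^n|S_j(\tau)-x|\Big)\le e^{-c'n^{1/3}}. \tag{6.3}$$
Under the new measure the $\chi_\ell$ remain independent, with densities bounded below by an absolute constant. Thus $\operatorname{Re}(\chi_\ell\ell^{-1/2+i\tau})$ has variance $\asymp1/\ell$.

Take $\lfloor n/L\rfloor$ disjoint groups of $L=\lceil n^{2/3}\rceil$ consecutive indices $j$. For a group $(j_0,j_0+L]$, put
$$Y=\frac1n\sum_{j_0<j\le j_0+L}(S_j(\tau)-x).$$
This depends only on the primes up to $y_{j_0+L}$. Conditionally on the primes up to $y_{j_0}$, it is a constant plus a sum of independent terms of size $O(L/n)$, with total variance $\asymp L^3/n^2\asymp1$.

By the Berry–Esseen theorem, the conditional probability that $|Y|\ge1$ is bounded below by an absolute constant for large $n$. Hence the conditional expectation of $e^{-\epsilon|Y|}$ is at most a constant less than $1$, depending only on $p$. The integrand in (6.3) is at most the product of the factors $e^{-\epsilon|Y|}$ over the groups. Successive conditioning proves (6.3).

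*Conclusion.* On $\{S^*\le x\}$ we have $S_j=x-|S_j-x|$. Also $|T|\,\mathbb Ee^{S_n(\tau)}\ll1$. So (6.1) and (6.3) give
$$\mathbb E[\Sigma;\,S^*\le x]\ll e^{\epsilon x-c'n^{1/3}}.$$
Apply Hölder's inequality on $\{S^*\le0\}$ and on $\{x-1<S^*\le x\}$ for $x=1,2,\dots$. By (6.2),
$$\mathbb E\Sigma^{p/2}\ll\sum_{x\ge0}(ne^{-x})^{1-p/2}\big(e^{\epsilon x-c'n^{1/3}}\big)^{p/2}\ll ne^{-c'pn^{1/3}/2}.$$
The series converges because $\epsilon p/2<1-p/2$. $\square$

Taking expectations in the inequality defining $K_p^*(\delta)$, Lemma 4 gives $K_p^*(\delta)\gg e^{cn^{1/3}}$ for $0<\delta\le e^{-n}$.

For $K_p(N)$, replace each $e^{U_\tau}$ with $\sum_{k\le n^2}U_\tau^k/k!$. We have $|U_\tau|\ll n$ on the critical line, and $\|U_\tau\|_{2k}\ll n+\sqrt{kn}$ by (2.4). For $k>n^2$ and large $n$, both quantities are at most $k/(2e)$. The truncation error is therefore at most $2^{-n^2}$, both on that line and in $\mathscr H^2$.

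Since $|T|\ll e^n$, Lemma 4 with $\sigma=0$ remains valid after truncation. The resulting polynomials have length at most $y_n^{n^2}\le\exp(e^{2n})$. Taking $n=\lfloor\frac12\log\log N\rfloor$ completes the proof of Theorem D. $\square$

## 7. Zeros: proof of Theorem E

**(i)** Put $\delta_n=n^{-2}2^{-n}$. The points
$$\tfrac12+\delta_n+ij2^{-n}\qquad(n\ge1,\ 0\le j<2^n)$$
form a bounded Blaschke sequence. Suppose that $f\not\equiv0$ vanishes on it and that $f/s\in H^2$. Then
$$\int_I|f(\tfrac12+\delta_n+it)|\,dt\le2^{-n}\int_I|f'(\tfrac12+\delta_n+it)|\,dt .$$
The left side has positive lower limit, since the boundary values of $f$ are nonzero almost everywhere.

Suppose also that $f$ is an element of $\mathscr H^p$ plus a function analytic across $\frac12+iI$. By (3.4), the right side is then $O(2^{-n}\delta_n^{\alpha_p-1})$, which tends to $0$. This is a contradiction.

Taking $f\in\mathscr H^p\subset\mathscr H^2$ proves the first assertion. For the second, take $f$ to be the Blaschke product of the sequence divided by $s$.

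**(ii)** Let $F\not\equiv0$, and choose $\sigma_1>2$ so that $F$ has no zeros in $\operatorname{Re}s\ge\sigma_1$. Put
$$L(\sigma)=1+\Big(\log^+\frac1{\sigma-1/2}\Big)^{1/3}.$$
By (5.1) and Jensen's inequality, the integral of $\log^+|F(\sigma+it)|$ over any unit interval is $O_F(L(\sigma))$.

The function $F$ is bounded in $\operatorname{Re}s\ge\sigma$. So $\log|F(\sigma_1+2)|$ is at most the Poisson integral of $\log|F|$ over the line $\operatorname{Re}s=\sigma$. This controls the negative part of $\log|F|$, and gives
$$\int_{\mathbb R}\big|\log|F(\sigma+it)|\big|\frac{dt}{1+t^2}\ll_FL(\sigma)\qquad(\tfrac12<\sigma\le\sigma_1+1). \tag{7.1}$$
In particular, $\log|F|$ is locally area integrable up to the critical line.

Let $\psi\in C_c^\infty(\mathbb R)$. Let $\eta$ be smooth, equal to $1$ on $(-\infty,\sigma_1]$ and to $0$ on $[\sigma_1+1,\infty)$. For $\frac12<\sigma\le1$, the distributional Laplacian of $(x-\sigma)_+\eta(x)\psi(t)$ is the measure $\psi(t)\,dt$ on the line $x=\sigma$, plus a uniformly bounded function supported in $[\sigma,\sigma_1+1]\times\operatorname{supp}\psi$. Green's formula therefore gives
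$$2\pi\sum_{F(\rho)=0}(\operatorname{Re}\rho-\sigma)_+\,\psi(\operatorname{Im}\rho)=\int\psi(t)\log|F(\sigma+it)|\,dt+O_{F,\psi}(1). \tag{7.2}$$
Take $\psi\ge1_I$ and $\sigma=\frac12+\frac\delta2$. Then (7.1) and (7.2) give the upper bound for $\mathcal Z_F(\delta)$.

For the lower bound, let
$$F=\sum_{n\ge n_0}e^{c_1n^{1/3}}Q_n,$$
with independent Gaussians. For small $c_1>0$, Lemma 4 shows that $\sum_n\mathbb E\|e^{c_1n^{1/3}}Q_n\|_p^{\min(p,1)}<\infty$. So $F\in\mathscr H^p$ almost surely.

For $t\in I$, the variable $F(\frac12+e^{-n}+it)$ is a centred complex Gaussian with standard deviation $\gg e^{c_1n^{1/3}}$. Choose $\psi\ge0$ supported in $I$ with $\int\psi=1$. A standard complex Gaussian has a finite moment of order $-1$, so Jensen's inequality gives
$$\mathbb E\exp\Big(-\int\psi(t)\log|F(\tfrac12+e^{-n}+it)|\,dt\Big)\ll e^{-c_1n^{1/3}}.$$
By Markov's inequality and Borel–Cantelli, almost surely the integral exceeds $c_1n^{1/3}/2$ for all large $n$. Then (7.2) gives $\mathcal Z_F(e^{-n})\gg n^{1/3}$. Monotonicity of $\mathcal Z_F$ finishes the proof. $\square$

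## References

[AH] D. R. Adams, L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[AM] V. Allu, D. K. Mondal, Local Nevanlinna embedding for Hardy space of Dirichlet series below critical exponent, arXiv:2610.25002.

[B] F. Bayart, Hardy spaces of Dirichlet series and their composition operators, *Monatsh. Math.* 136 (2002).

[BH] F. Bayart, Y. Heurteaux, Multifractal phenomena and packing dimension, arXiv:1610.00981.

[C] B. Chen, X. Fang, F. Guo, S. Hou, Y. Shao, Q. Zhou, The local embedding problem for Hardy spaces of Dirichlet series, arXiv:2609.11560.

[CG] B. J. Cole, T. W. Gamelin, Representing measures and Hardy spaces for the infinite polydisk algebra, *Proc. London Math. Soc.* 53 (1986).

[F] K. Ford, The distribution of integers with a divisor in a given interval, *Ann. of Math.* 168 (2008).

[FZ] M. Fang, O. Zeitouni, Slowdown for time inhomogeneous branching Brownian motion, *J. Stat. Phys.* 149 (2012).

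[Ha] A. J. Harper, Moments of random multiplicative functions, I, *Forum Math. Pi* 8 (2020).

[He] H. Helson, Hankel forms and sums of random variables, *Studia Math.* 176 (2006).

[HLS] H. Hedenmalm, P. Lindqvist, K. Seip, A Hilbert space of Dirichlet series and systems of dilated functions in $L^2(0,1)$, *Duke Math. J.* 86 (1997).

[HS] H. Hedenmalm, E. Saksman, Carleson's convergence theorem for Dirichlet series, *Pacific J. Math.* 208 (2003).

[K] D. Koukoulopoulos, Localized factorizations of integers, *Proc. London Math. Soc.* 101 (2010).

[KQ] S. V. Konyagin, H. Queffélec, The translation 1/2 in the theory of Dirichlet series, *Real Anal. Exchange* 27 (2001/02).

[OS] J.-F. Olsen, E. Saksman, On the boundary behaviour of the Hardy spaces of Dirichlet series and a frame bound estimate, *J. Reine Angew. Math.* 663 (2012).

[P] K.-M. Perfekt, A Fejér–Riesz inequality for Dirichlet series, arXiv:2609.03855.

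[S] K. Seip, Zeros of functions in Hilbert spaces of Dirichlet series, *Math. Z.* 274 (2013).

[SS] E. Saksman, K. Seip, Some open questions in analysis for Dirichlet series, *Contemp. Math.* 679 (2016).

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.
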